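# A coarea inequality for the symmetric gradient, and brittle fracture in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove three results on brittle fracture in linearized elasticity, in every dimension $n\ge2$.

1. The crack of a minimizer of the Griffith energy is a $C^{1,\gamma}$ hypersurface outside a closed $\mathcal H^{n-1}$-null set.
2. The Francfort–Marigo model of quasistatic crack growth has a solution, with no topological restriction on the cracks.
3. A piecewise Korn inequality holds in $GSBD^p$ with no loss of exponent.

The first two results were known only in the plane. The third was known only in the plane and with a loss of exponent. All three come from one construction, based on counting the gaps that the crack cuts on lines. It yields a logarithmic substitute for the coarea formula.

## 1. Introduction

Write $\mathcal H=\mathcal H^{n-1}$ and $e(u)=\frac12(\nabla u+\nabla u^T)$. Let $Q(\xi)=\mathbb C\xi:\xi$ be a positive definite quadratic form on symmetric matrices. The Griffith energy of a displacement $u$ with jump set $J_u$ is
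$$\int Q(e(u))\,dx+\mathcal H(J_u).$$
Its natural domain is Dal Maso's space $GSBD^2$ [DM]. Here $GSBD^p$ denotes the $GSBD$ functions with $e(u)\in L^p$ and $\mathcal H(J_u)<\infty$. A *rigid motion* is an affine map with skew-symmetric gradient.

### 1.1. Previous results

Minimizers exist [DM, CC21]. Their jump sets are essentially closed, by Conti–Focardi–Iurlano [CFI] for $n=2$ and Chambolle–Conti–Iurlano [CCI] for all $n$. For the scalar Mumford–Shah energy, the next steps were partial regularity [AFP97] and the existence of quasistatic evolutions [FL]. The scalar theory relies on the coarea formula, for which no counterpart involving only $e(u)$ was known. To our knowledge, the best previous results are as follows.

**Regularity.** In the plane, partial regularity was proved for connected cracks by Babadjian–Iurlano–Lemenant [BIL]. Friedrich–Labourie–Stinson [FLS1, FLS2] removed the connectedness assumption and bounded the dimension of the singular set. For $n\ge3$, Labourie–Lemenant [LL] proved regularity at flat points where the crack topologically separates a ball. They left open whether this happens almost everywhere. The best unconditional result for $n\ge3$ is uniform rectifiability, due to Labourie [La].

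**Evolution.** The model was proposed by Francfort and Marigo [FM]. Existence is known for antiplane shear [FL] and for nonlinear energies that control the full gradient [DFT]. In linearized elasticity it is known only for $n=2$. Chambolle [Ch] treated cracks with a bounded number of components, and Friedrich–Solombrino [FS] treated general cracks.

**Korn inequalities.** In every dimension, Korn's inequality holds outside an exceptional set, which is small when $J_u$ is small [CCS]. For jump sets of arbitrary size, Friedrich [Fr] proved a piecewise Korn inequality in the plane. It bounds the gradient in $L^q$, $q<2$, by the strain in $L^2$.

### 1.2. New results

**Theorem A (partial regularity).** *Let $\Omega\subset\mathbb R^n$ be a bounded Lipschitz domain, $\beta>0$, $\kappa\ge0$ and $g\in L^\infty(\Omega;\mathbb R^n)$. Let $u\in GSBD^2(\Omega)$ minimize*
$$\int_\Omega \big(Q(e(u))+\kappa|u-g|^2\big)\,dx+\beta\,\mathcal H(J_u)$$
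*with respect to compactly supported perturbations, and let $K=\Omega\cap\overline{J_u}$. For every $\gamma\in(0,\frac12)$ there is a relatively closed set $\Sigma\subset K$ with $\mathcal H(\Sigma)=0$ such that $K\setminus\Sigma$ is a $C^{1,\gamma}$ hypersurface.*

To state the second result, let $\Omega$ be a bounded Lipschitz domain and $\Omega'$ an open ball containing $\overline\Omega$. Let $g\in W^{1,1}([0,T];H^1(\Omega;\mathbb R^n))$ be the boundary datum. We write the displacement as $g(t)+z$, and set
$$\mathcal Z=\{z\in GSBD^2(\Omega'):z=0\text{ a.e. outside }\Omega\},\qquad \mathcal W(t,z)=\int_\Omega Q\big(e(g(t)+z)\big)\,dx .$$
As usual, the set $J_z\cap\partial\Omega$ where the boundary condition fails counts as crack. Inclusions between cracks are meant up to $\mathcal H$-null sets.

Let $z\in\mathcal Z$, and let $\Gamma\subset\overline\Omega$ be countably rectifiable with $\mathcal H(\Gamma)<\infty$. The pair $(z,\Gamma)$ is *stable at time $t$* if $J_z\subset\Gamma$ and
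$$\mathcal W(t,z)\le \mathcal W(t,\phi)+\mathcal H(J_\phi\setminus\Gamma)\qquad\text{for all }\phi\in\mathcal Z .$$

**Theorem B (quasistatic evolution).** *Let $(z_0,\Gamma_0)$ be stable at time $0$. There are pairs $(z(t),\Gamma(t))$, $t\in[0,T]$, starting from $(z_0,\Gamma_0)$, such that:*

1. *$\Gamma(s)\subset\Gamma(t)$ for $s\le t$;*
2. *$(z(t),\Gamma(t))$ is stable at time $t$, for every $t$;*
3. *the energy $\mathcal E(t)=\mathcal W(t,z(t))+\mathcal H(\Gamma(t))$ satisfies, for every $t$,*
$$\mathcal E(t)=\mathcal E(0)+2\int_0^t\!\!\int_\Omega\mathbb C\,e(g(s)+z(s)):e(\dot g(s))\,dx\,ds .$$

A traction-free part of $\partial\Omega$ is modelled by including it in $\Gamma_0$. Stable initial pairs exist by the minimization argument of §4.2.

**Theorem C (piecewise Korn inequality).** *Let $\Omega$ be a bounded Lipschitz domain, $1<p<\infty$ and $u\in GSBD^p(\Omega)$. There are a Caccioppoli partition $(P_j)$ of $\Omega$ and rigid motions $a_j$ such that $v=u-\sum_ja_j\chi_{P_j}$ belongs to $GSBV^p(\Omega;\mathbb R^n)$ and*
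$$\sum_j\mathcal H(\partial^*P_j)\le C\big(1+\mathcal H(J_u)\big),\qquad \|v\|_{L^p}+\|\nabla v\|_{L^p}\le C\|e(u)\|_{L^p},$$
*where $C=C(n,p,\Omega)$.*

We now state the substitute for the coarea formula. A *crack pair* $(u,K)$ consists of a compact set $K\subset\mathbb R^n$ with $\mathcal H(K)<\infty$ and a continuous map $u\in W^{1,p}_{\rm loc}(\mathbb R^n\setminus K;\mathbb R^n)$ with bounded support and $e(u)\in L^p$. The Hausdorff content of a set $A$ is
$$\mathcal H_\infty(A)=\inf\Big\{\sum r_i^{n-1}:A\subset\bigcup B_{r_i}(x_i)\Big\}.$$

**Theorem D (coarea inequality).** *Let $1<p<\infty$, and let $(u,K)$ be a crack pair with $u=0$ outside a ball of radius $R$. For every $s>0$ there is a set $Z$ such that*
$$\mathcal H_\infty(Z)\le \frac{CR^{p-1}}{s^{p}}\int|e(u)|^p,\qquad \int_s^\infty\mathcal H_\infty\big(\{|u|=t\}\setminus(K\cup Z)\big)\,\frac{dt}t\le C\,\mathcal H(K).$$
*Here $C=C(n,p)$, and the integral in $t$ is an upper integral.*

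Thus, if $u$ takes very different values on the two sides of a crack, the holes in the crack can be closed at small cost.

### 1.3. Notation and quoted results

We write $\partial^*E$ for the essential boundary of $E$, $E^{(t)}$ for its points of density $t$, and $\operatorname{Per}E=\mathcal H(\partial^*E)$. The mean of $f$ on $A$ is $\langle f\rangle_A$. Cubes have sides parallel to the axes, $\ell(q)$ is the side length of $q$, and $\Lambda q$ is its concentric dilate. The uncentred maximal operator over cubes is $\mathcal M$.

We use freely the theory of $BV$, $GSBV$ and Caccioppoli partitions in [AFP], and the existence of finite traces of $GSBD$ functions on $C^1$ hypersurfaces [DM]. We also use the following four results.

**(Q1)** [CCI]. In the setting of Theorem A, $\mathcal H(K\setminus J_u)=0$ and $u\in C^1(\Omega\setminus K)$. Moreover $\mathcal H(K\cap B_r(x))\ge\vartheta r^{n-1}$ whenever $x\in K$, $B_r(x)\Subset\Omega$ and $r<R_1$. The constants $\vartheta,R_1>0$ depend only on $n,\mathbb C,\beta,\kappa,\|g\|_\infty$.

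**(Q2)** [CC19, Theorem 1.1]. Let $U$ be a bounded Lipschitz domain and $u\in GSBD^p(U)$. There are relatively closed sets $K_k\subset U$ and maps $u_k\in SBV^p\cap L^\infty$, locally Lipschitz in $U\setminus K_k$, such that $u_k\to u$ in measure, $e(u_k)\to e(u)$ in $L^p$, and $\mathcal H(K_k\triangle J_u)\to0$.

**(Q3)** [CC23, Theorem 1.1]. Let $z_k\in GSBD^2(\Omega')$ have bounded Griffith energy. Along a subsequence, there are a Caccioppoli partition $(P_j)$, rigid motions $a_k^j$ and $z\in GSBD^2(\Omega')$ such that:

- $z_k-a_k^j\to z$ a.e. on $P_j$;
- $|a_k^i-a_k^j|\to\infty$ a.e. for $i\ne j$;
- $e(z_k)\rightharpoonup e(z)$ in $L^2$.

**(Q4)** Scalar jump transfer [FL, Theorem 2.1]. Let $h_k,h\in SBV(\Omega')$ satisfy $h_k\to h$ in $L^1$, $J_{h_k}\subset\overline\Omega$, $|\nabla h_k|\le1$ and $\sup_k\mathcal H(J_{h_k})<\infty$. Let $\phi\in SBV^2(\Omega')$. Along a subsequence, there are $\phi_k\in SBV^2(\Omega')$, equal to $\phi$ outside $\overline\Omega$, such that $\nabla\phi_k\to\nabla\phi$ in $L^2$ and
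$$\mathcal H\big((J_{\phi_k}\setminus J_{h_k})\setminus(J_\phi\setminus J_h)\big)\to0 .$$

**Sources of ideas.** Using lines that miss the crack to obtain local rigidity comes from [CCF]; see also [La]. The counting in Lemma 2.3 is related to the non-monotonicity estimates of [CKN, FOR]. The gradient bound in Lemma 2.2 uses the geometry of monotone maps, as in [AA]. Section 3 uses stopping cubes in the style of [Le]. Section 4.2 follows the scheme of [FL, FS]. Section 5 is a blow-up argument of De Giorgi type, with competitors built by extension as in [BIL, LL].

## 2. Lines that miss the crack

Fix a crack pair $(u,K)$ and put $\mathsf e=|e(u)|$. Constants in Sections 2 and 3 depend only on $n$ and $p$, unless stated otherwise. We often use the following standard fact.

**(P)** If a polynomial of degree at most two is bounded by $s$ on a fixed proportion of a cube, or of a product of two cubes, then it is bounded by $Cs$ on the whole set.

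Let $If(x)=\int f(y)|x-y|^{1-n}dy$.

**Lemma 2.1.**

(a) *If $a$ is a rigid motion, $B$ is a ball of radius $r$, and $M=\sup_B|a|>0$, then $\mathcal H_\infty(B\cap\{|a|\le t\})\le Cr^{n-1}t/M$ for all $t\ge0$.*

(b) *If $f\ge0$ vanishes outside a ball of radius $R$, then $\mathcal H_\infty(\{If>s\})\le CR^{p-1}s^{-p}\int f^p$.*

*Proof.* (a) We may assume that $0<t<M/2$ and that the set is nonempty. Then $\|\nabla a\|\ge M/(4r)$. The largest singular value of a skew matrix has multiplicity at least two. So the set lies within distance $8rt/M$ of an $(n-2)$-plane, and is covered by $C(M/t)^{n-2}$ balls of radius $rt/M$.

(b) Suppose that $\int_{B_r(x)}f^p\le\lambda r^{n-1}$ for all $r$. Hölder's inequality gives
$$r^{1-n}\int_{B_r(x)}f\le C\lambda^{1/p}\big(r^{1-n}\min(r,R)^n\big)^{1-1/p}.$$
Summing over dyadic $r$ gives $If(x)\le C\lambda^{1/p}R^{1-1/p}$. By the Vitali lemma, the remaining points have content at most $C\lambda^{-1}\int f^p$. Take $\lambda=cs^pR^{1-p}$. ∎

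Say that $x$ *sees* $y$ if the segment $[x,y]$ misses $K$. For almost every such pair,
$$|(u(x)-u(y))\cdot(x-y)|\le|x-y|^2m(x,y),\qquad m(x,y):=\int_0^1\mathsf e(x+t(y-x))\,dt. \tag{2.1}$$
For any cube $q$, a change of variables gives $\langle m\rangle_{q\times q}\le2^n\langle\mathsf e\rangle_q$.

Let $\mathbb P$ be the uniform probability on $S^{n-1}$. Define
$$t(x,\xi)=\inf\{t\ge0:x+t\xi\in K\},\qquad \operatorname{gap}(x,\xi)=t(x,\xi)+t(x,-\xi),$$
$$\varphi_r(x)=\mathbb P\{\xi:t(x,\xi)\le r\},\qquad\psi_r(x)=\mathbb P\{\xi:\operatorname{gap}(x,\xi)\le r\}.$$
Both $\varphi_r$ and $\psi_r$ increase with $r$. The *opacity* of a cube is
$$b(q)=\langle\varphi_{\sqrt n\,\ell(q)}\rangle_q .$$
The proportion of pairs in $q\times q$ that do not see each other is at most $Cb(q)$. Fix $\theta=2^{-n-4}$.

**Lemma 2.2.** *There is $\eta=\eta(n)>0$ with the following property. If $b(q)\le\eta$, then there are a rigid motion $a_q$ and a set $G_q\subset q$ with $|q\setminus G_q|\le\theta|q|$ such that*
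$$\ell(q)^{-1}|u-a_q|+|\nabla u-\nabla a_q|\le C\langle\mathsf e\rangle_q\quad\text{on }G_q .$$

*Proof.* Scale so that $\ell(q)=1$, and put $\lambda=\langle\mathsf e\rangle_q$.

*Step 1: the bound on $u-a_q$, when $b(q)\le\eta_0$ for a small $\eta_0(n)$.* Call $(x,y)\in q\times q$ good if $|(u(x)-u(y))\cdot(x-y)|\le\lambda/\eta_0$. By (2.1), the other pairs have measure at most $C\eta_0$.

Choose $x_0,\dots,x_n$ at random in small fixed balls around the vertices of a fixed nondegenerate simplex in $q$. For some choice, all pairs $(x_i,x_j)$ are good, and all pairs $(x_i,y)$ are good for $y$ outside a set of measure $C\eta_0\le\theta$.

The affine interpolant of $u$ at the points $x_i$ then has symmetric gradient at most $C\lambda$. So some rigid motion $a$ satisfies $|u(x_i)-a(x_i)|\le C\lambda$ for all $i$. For $y$ as above, $|(u(y)-a(y))\cdot(y-x_i)|\le C\lambda$ for all $i$. Subtracting these relations gives $|u(y)-a(y)|\le C\lambda$.

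Suppose that $q'\subset q''$ both have opacity at most $\eta_0$ and that $\ell(q'')=2\ell(q')$. Their good sets overlap on at least half of $q'$. By (P),
$$\sup_{q'}|a_{q'}-a_{q''}|\le C\ell(q')\langle\mathsf e\rangle_{q''}. \tag{2.2}$$

*Step 2: the gradient.* Let $G$ be the set of $x\in q\setminus K$ where $\mathcal M(\varphi_{\sqrt n}\chi_q)\le\eta_0$ and $\mathcal M(\mathsf e\chi_q)\le A\lambda$. For $A$ large and $\eta$ small, $|q\setminus G|\le\theta/2$.

If $x\in G$, Step 1 applies to every cube $q'$ with $x\in q'\subset q$. Halve $q'$ repeatedly around $x$, sum (2.2), and use the continuity of $u$ at $x$. This gives $|u(x)-a_{q'}(x)|\le C\lambda\ell(q')$.

Any $x,y\in G$ lie in a common cube $q'\subset q$ of side at most $|x-y|$. Hence, for any $\mu>C\lambda$,
$$|(u(x)-u(y))\cdot(x-y)|\le\mu|x-y|^2\qquad(x,y\in G),$$
and $|u-a_q|+\mathsf e\le\mu$ a.e. on $G$. Therefore $\Psi(x)=u(x)-a_q(x)+2\mu x$ is injective on $G$, and its image has diameter at most $C\mu$.

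Write $\nabla\Psi=S+W$, with $S$ symmetric and $W$ skew. The eigenvalues of $S$ lie in $[\mu,3\mu]$, so
$$\det\nabla\Psi=\det S\,\det\big(\mathrm{Id}+S^{-1/2}WS^{-1/2}\big)\ge c\mu^{n-2}|W|^2 .$$
The area formula gives $\int_G\det\nabla\Psi\le C\mu^n$, and so $\int_G|W|^2\le C\mu^2$. Let $\mu\downarrow C\lambda$ and apply Chebyshev's inequality. ∎

Call a dyadic cube *clear* if $b(q)\le\eta$, and *very clear* if $b(q)\le\eta/2$. Fix $a_q$ and $G_q$ for each clear cube. The next lemma is the main point of the paper.

**Lemma 2.3.** *There are $\Lambda=\Lambda(n)$ and a family $\mathcal B$ of dyadic cubes with*
$$\sum_{q\in\mathcal B}\ell(q)^{n-1}\le C\,\mathcal H(K) \tag{2.3}$$
*such that the following holds. For every clear $q\notin\mathcal B$ there is a very clear cube $q^+\subset\Lambda q$ with $\ell(q^+)=2\ell(q)$ and*
$$\sup_q|a_q-a_{q^+}|\le C\ell(q)\langle\mathsf e\rangle_{\Lambda q}. \tag{2.4}$$

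*Proof.* Let $L=L(n)$ be large. For a dyadic cube $q$ with side $\ell$ and centre $x_q$, put $R=L\ell$ and $B=B_{2R}(x_q)$. Declare $q\in\mathcal B$ if
$$\int_B\psi_{6R}>|q|/2 .$$

On a line in direction $\xi$ that meets $K$ in $N<\infty$ points, the integral of $1/\operatorname{gap}(\cdot,\xi)$ equals $(N-1)_+$. The integral of $N$ over all lines in that direction is at most $\mathcal H(K)$. Since the balls $B$ of a given size have bounded overlap,
$$\sum_{q\in\mathcal B}\ell(q)^{n-1}\le C\sum_{k\in\mathbb Z}2^{-k}\int\psi_{6L2^k}\le C\iint\frac{dx\,d\mathbb P(\xi)}{\operatorname{gap}(x,\xi)}\le C\,\mathcal H(K).$$

Now let $q\notin\mathcal B$ be clear. Let $U$ be the union of the dyadic cubes of side $2\ell$ that meet $\bigcup_{x\in q}B_R(x)$. For large $L$ we have $U\subset B$ and $|U|\le2|B_R|$.

*Many pairs in $q\times U$ see each other.* If $\operatorname{gap}(x,\xi)>6R$, then $x$ sees to distance $R$ in one of the directions $\pm\xi$. So $x$ sees at least a proportion $(1-\psi_{6R}(x))/2$ of $B_R(x)$. Since $q\notin\mathcal B$, the pairs in $q\times U$ that see each other have measure at least $|q||B_R|/4$.

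*Most cubes in $U$ are very clear.* Put $s=2\sqrt n\,\ell$, which is at most $R$. On a chord of $B$ in direction $\xi$, consider the points with $t(x,\xi)\le s$ and $\operatorname{gap}(x,\xi)>6R$. Each lies within distance $s$ of the forward endpoint of a gap longer than $6R$. Such endpoints are more than $6R$ apart, so at most one is relevant. Hence
$$\int_B\varphi_s\le CsR^{n-1}+\int_B\psi_{6R}\le C|B_R|/L .$$
The cubes of $U$ that are not very clear have total volume at most $(2/\eta)\int_B\varphi_s$. This is at most $|B_R|/8$ if $L$ is large.

It follows that, for some very clear $q^+\subset U$, at least $1/16$ of the pairs in $q\times q^+$ see each other. Choose $\Lambda$ so that $B\subset\Lambda q$. Discard the pairs outside $G_q\times G_{q^+}$ and those with $m>C\langle\mathsf e\rangle_{\Lambda q}$. Since $2\theta\le1/32$, a proportion $1/64$ remains. On these pairs, (2.1) and Lemma 2.2 give
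$$|(a_q(x)-a_{q^+}(y))\cdot(x-y)|\le C\ell^2\langle\mathsf e\rangle_{\Lambda q}.$$
By (P), the same holds on all of $q\times q^+$. As $a_{q^+}$ is rigid, the left side equals $|(a_q-a_{q^+})(x)\cdot(x-y)|$. Varying $y\in q^+$ gives (2.4). ∎

Let $x\notin K$. A *chain of $x$* is a sequence of clear cubes $q_k$ of side $2^k$, indexed by all $k\le k_0$ or by all $k\in\mathbb Z$, such that:

- $x\in q_k$ for all sufficiently negative $k$;
- each $q_{k+1}$ is either the dyadic parent of $q_k$ or the cube $q_k^+$.

Summing a geometric series gives $\operatorname{dist}(x,q_k)\le C2^k$. After enlarging $\Lambda$, we may thus assume that $x\in\Lambda q_k$. Summing (2.2) and (2.4) along the chain gives
$$|u(x)-a_{q_k}(x)|\le C_0\,I\big(\mathsf e\chi_{B_{C2^k}(x)}\big)(x). \tag{2.5}$$
Here we used that $a_{q_j}(x)\to u(x)$ as $j\to-\infty$ whenever the right side is finite. This follows from Lemma 2.2, (P) and the continuity of $u$ at $x$.

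**Proof of Theorem D.** Let $Z=\{C_0I\mathsf e>s/2\}$. Lemma 2.1(b) bounds its content.

Let $x\notin K\cup Z$ with $|u(x)|=t>s$. All small dyadic cubes containing $x$ are clear. Start from one of them and apply $q\mapsto q^+$ for as long as possible.

Suppose the chain does not end. Since $u$ has bounded support, Lemma 2.2 and (P) give $|a_{q_k}(x)|\le C2^{k(1-n)}\int\mathsf e$ for large $k$. Then (2.5) gives $|u(x)|\le s/2$, a contradiction.

So the chain ends at a clear cube $q\in\mathcal B$. By (2.5), $t/2\le|a_q(x)|\le2t$. Let $B_q$ be the ball circumscribed about $\Lambda q$, and put $M_q=\sup_{B_q}|a_q|$. Then $x\in B_q$ and $t\le2M_q$. Lemma 2.1(a) yields
$$\mathcal H_\infty\big(\{|u|=t\}\setminus(K\cup Z)\big)\le C\sum_{q\in\mathcal B\text{ clear},\ t\le2M_q}\ell(q)^{n-1}\frac t{M_q}.$$
Integrate against $dt/t$ and use (2.3). ∎

**Corollary 2.4.** *Let $B$ be a ball of radius $r$, let $u\in GSBD^2(B)$, and let $0<s<S$. There are sets $E,W\subset B$ of finite perimeter such that, up to null sets,*
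$$\{|u|>S\}\setminus W\subset E\subset\{|u|\ge s\},$$
*and*
$$\mathcal H(B\cap\partial^*E\setminus J_u)+\operatorname{Per}W\le C\,\frac{\mathcal H(J_u)+r^{n-1}}{\log(S/s)}+\frac{Cr}{s^2}\int_B|e(u)|^2 .$$

*Proof.* Take $u_k,K_k$ from (Q2) and apply Theorem D to $(u_k\chi_B,K_k\cup\partial B)$. For some $t_k\in(s,S)$, the set $\{|u_k|=t_k\}\setminus K_k$ has content bounded by the right side above, up to $o(1)$. Cover it by open balls, almost optimally, and let $W_k$ be the intersection of their union with $B$. Then $\operatorname{Per}W_k$ obeys the same bound.

Put $E_k=\{|u_k|>t_k\}\setminus W_k$. Since $u_k$ is continuous off $K_k$,
$$B\cap\partial^*E_k\subset K_k\cup\partial^*W_k .$$
Let $E,W$ be subsequential $L^1$ limits. It remains to note that $E\mapsto\mathcal H(B\cap\partial^*E\setminus J_u)$ is lower semicontinuous. This follows from lower semicontinuity of the perimeter in $B\setminus J'$, for compact sets $J'\subset J_u$ of almost full measure. ∎

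## 3. Proof of Theorem C

We first treat a crack pair with $K\cup\operatorname{supp}u\subset Q_0=[0,1)^n$. In Steps 1–3 we use all dyadic cubes of $\mathbb R^n$ of side at most $1$.

**Step 1: runs.** The maximal very clear cubes are the first *tops*. The *run* of a top $T$ consists of the cubes $q\subset T$ such that every dyadic cube between $q$ and $T$, inclusive, is clear. The *exits* of $T$ are its maximal subcubes that are not clear. The maximal very clear cubes inside the exits are the next tops, and so on. Every very clear cube belongs to exactly one run.

Since $\varphi_r$ increases with $r$, the exits of $T$ have total volume at most
$$\eta^{-1}\int_T\varphi_{\sqrt n\ell(T)}\le|T|/2 .$$
Hence the tops contained in any dyadic cube $R$ have total volume at most $2|R|$.

**Step 2: principal cubes.** Each top is declared *principal*. If $S$ is principal, its *successors* are the maximal cubes $q\subsetneq S$ of the same run for which
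$$|q\setminus G_S|>2^{-n-1}|q|\qquad\text{or}\qquad\langle\mathsf e\rangle_q>4\langle\mathsf e\rangle_S .$$
They are declared principal as well. Their total volume is at most $(2^{n+1}\theta+\frac14)|S|\le|S|/2$. Let $\mathcal S$ be the family of all principal cubes.

Given a dyadic cube $R$, at most one run whose top strictly contains $R$ has cubes inside $R$. Together with Step 1, this gives
$$\sum_{S\in\mathcal S,\ S\subset R}|S|\le6|R|. \tag{3.1}$$

Let $q\subset S$ belong to the run of $S$, and suppose that $q$ is not strictly contained in a successor of $S$. Considering the parent of $q$ when $q\ne S$, we see that $|q\setminus G_S|\le|q|/2$ and $\langle\mathsf e\rangle_q\le C\langle\mathsf e\rangle_S$. Thus $G_q$ meets $G_S$, and Lemma 2.2 gives $|\nabla a_q-\nabla a_S|\le C\langle\mathsf e\rangle_S$. Iterating, for $q\subset q'$ in one run we get
$$|\nabla a_q-\nabla a_{q'}|\le C\sum_S\langle\mathsf e\rangle_S, \tag{3.2}$$
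where $S$ ranges over the principal cubes of that run that contain $q$.

Define $\mathcal A=\sum_{S\in\mathcal S}\langle\mathsf e\rangle_{\Lambda S}\chi_{\Lambda S}$. For $h\ge0$, (3.1) and the layer-cake formula give
$$\int\mathcal Ah\le C\sum_{S\in\mathcal S}|S|\inf_S(\mathcal M\mathsf e\,\mathcal Mh)\le C\int\mathcal M\mathsf e\,\mathcal Mh .$$
By duality, $\|\mathcal A\|_p\le C\|\mathsf e\|_p$.

**Step 3: gradients along chains.** For $x\notin K$, all small dyadic cubes containing $x$ lie in one run. We build a chain of $x$ as follows. Within a run, pass to parents until the top $T$ is reached. Stop if $T\in\mathcal B$ or $\ell(T)=1$. Otherwise pass to $T^+$, which is very clear and so lies in a run, and continue.

Each run is visited at most once. The jump from $T$ to $T^+$ changes the gradient by at most $C\langle\mathsf e\rangle_{\Lambda T}$, and $T$ is principal. At Lebesgue points of $\nabla u$, Lemma 2.2 gives
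$$\limsup_{k\to-\infty}|\nabla u(x)-\nabla a_{q_k}|\le C\mathsf e(x).$$
With (3.2), we conclude that for a.e. $x$ and every cube $q_k$ of its chain,
$$|\nabla u(x)-\nabla a_{q_k}|\le C\big(\mathsf e(x)+\mathcal A(x)\big). \tag{3.3}$$

**Step 4: the partition.** Fix $p_0=(1+p)/2$ and large constants $\Lambda_1,\Lambda_2$. Let $R\subset Q_0$ be a dyadic cube of side $2^k$. List the motions $a_q$ of the clear cubes $q$ of side $2^k$ with $\Lambda q\cap R\neq\emptyset$. There are at most $N=N(n)$ of them.

Let $R^*$ be a fixed dilate of $R$ containing the balls that appear in (2.5) for $x\in R$. Put
$$s_R=\Lambda_1\,\ell(R)\,\langle\mathsf e^{p_0}\rangle_{R^*}^{1/p_0}.$$
Link two listed motions if $\sup_R|a-a'|\le\Lambda_2s_R$. Call the connected components of this graph *clusters*. Consider the following subsets of $R$:

- the set where $C_0I(\mathsf e\chi_{R^*})>s_R$;
- the sets $\{|a-a'|\le2s_R\}$, for $a,a'$ in different clusters.

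By Lemma 2.1, their total content is at most $C(\Lambda_1^{-p_0}+\Lambda_2^{-1})\ell(R)^{n-1}$. This also holds if $s_R=0$. For suitable $\Lambda_1,\Lambda_2$, they are therefore covered by a family $\mathcal X(R)$ of dyadic subcubes of $R$ with
$$\sum_{R'\in\mathcal X(R)}\ell(R')^{n-1}\le\tfrac12\ell(R)^{n-1}.$$

Let $\mathcal F_0$ consist of $Q_0$ and of all dyadic $R\subset Q_0$ that meet $\Lambda q$ for some $q\in\mathcal B$ with $\ell(q)=\ell(R)$. Put $\mathcal F_{m+1}=\bigcup_{R\in\mathcal F_m}\mathcal X(R)$ and $\mathcal F=\bigcup_m\mathcal F_m$. By (2.3),
$$\sum_{R\in\mathcal F}\ell(R)^{n-1}\le C(1+\mathcal H(K)).$$
In particular, almost every $x\in Q_0$ lies in a smallest cube of $\mathcal F$. Let $F_R$ be the set of points for which this cube is $R$. The set $F_R$ is obtained from $R$ by removing its maximal proper subcubes in $\mathcal F$, so
$$\sum_{R\in\mathcal F}\operatorname{Per}F_R\le2\sum_{R\in\mathcal F}\operatorname{Per}R\le C(1+\mathcal H(K)). \tag{3.4}$$

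Let $x\in F_R\setminus K$. Its chain reaches the size of $R$, because otherwise $x$ would lie in a smaller cube of $\mathcal F_0$. By (2.5) and the choice of $\mathcal X(R)$, the chain provides a listed motion $a$ with $|u(x)-a(x)|\le s_R$.

For each cluster $c$, put
$$U_c=\bigcup_{a\in c}\{x\in R\setminus K:|u(x)-a(x)|\le s_R\},\qquad P_{R,c}=F_R\cap U_c .$$
The sets $U_c$ are relatively closed in $R\setminus K$, and two of them can meet only inside the cubes of $\mathcal X(R)$. So the sets $P_{R,c}$ partition $Q_0$ up to a null set.

A point of $F_R^{(1)}\setminus K$ lies in no cube of $\mathcal X(R)$. It therefore has a neighbourhood that meets only one $U_c$. Hence
$$\partial^*P_{R,c}\subset\partial^*F_R\cup(K\cap F_R^{(1)}).$$
The sets $F_R^{(1)}$ are disjoint, so (3.4) gives $\sum_{R,c}\operatorname{Per}P_{R,c}\le C(1+\mathcal H(K))$.

Choose a motion $a_{R,c}$ in each cluster. For $x\in P_{R,c}$, the motion provided by the chain of $x$ belongs to $c$. It thus differs from $a_{R,c}$ by at most $N\Lambda_2s_R$ on $R$. With (3.3), we obtain
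$$|u-a_{R,c}|+|\nabla u-\nabla a_{R,c}|\le C\big(\mathsf e+\mathcal A+(\mathcal M\mathsf e^{p_0})^{1/p_0}\big)\quad\text{a.e. on }P_{R,c}.$$
The right side has $L^p$ norm at most $C\|\mathsf e\|_p$. This proves both estimates of Theorem C for crack pairs.

**Step 5: general $u$.** Rescale so that $\overline\Omega\subset Q_0$. Apply Steps 1–4 to $(u_k\chi_\Omega,K_k\cup\partial\Omega)$, with $u_k,K_k$ from (Q2), and intersect the pieces with $\Omega$. The resulting maps $v_k=u_k-\sum_ja_j^k\chi_{P_j^k}$ lie in $GSBV^p$. They are bounded in $L^p$, as are their gradients, and their jump sets have bounded measure.

Order the pieces by decreasing volume. By the compactness theorems [AFP, Theorems 4.19 and 4.36], along a subsequence the partitions converge to a Caccioppoli partition $(P_j)$, and $v_k\to v\in GSBV^p$ a.e. The estimates pass to the limit. If $|P_j|>0$, the rigid motions $a_j^k$ converge in measure on $P_j$ to $u-v$. Hence $u-v$ is rigid on $P_j$. ∎

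## 4. Proof of Theorem B

### 4.1. Jump transfer

Let $z_k\in\mathcal Z$ have bounded energy, and apply (Q3). If $P_j$ meets $\Omega'\setminus\Omega$ in positive measure, then $a_k^j$ converges as $k\to\infty$. So there is only one such piece, say $P_0$. After adding $\lim_ka_k^0$ to $z$ on $P_0$, we may assume that $a_k^0=0$ and $z\in\mathcal Z$.

We write $z_k\rightsquigarrow z$ when the energies are bounded and the conclusions of (Q3) hold with this normalization.

**Proposition 4.1.** *Let $\Gamma_*\subset\Gamma_k\subset\overline\Omega$ be Borel sets with $\sup_k\mathcal H(\Gamma_k)<\infty$. For $i$ in a countable set, let $z_k^i\rightsquigarrow z^i$ with $J_{z_k^i}\subset\Gamma_k$. Put $\Gamma=\Gamma_*\cup\bigcup_iJ_{z^i}$. Then:*

(a) *$\mathcal H(\Gamma)\le\liminf_k\mathcal H(\Gamma_k)$.*

(b) *For every $\phi\in\mathcal Z$ and $\varepsilon>0$ there are $\phi_k\in\mathcal Z$ such that, along a subsequence,*
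$$\limsup_k\|e(\phi_k)-e(\phi)\|_2\le\varepsilon,\qquad\limsup_k\mathcal H(J_{\phi_k}\setminus\Gamma_k)\le\mathcal H(J_\phi\setminus\Gamma)+\varepsilon .$$

*Proof. Step 1: reduction to scalar functions.* Let $\Gamma'$ be a finite union of the sets $J_{z^i}$, and let $\varepsilon>0$. We construct, along a subsequence, functions $h_k,h$ as in (Q4) such that
$$\mathcal H(\Gamma'\setminus J_h)+\limsup_k\mathcal H(J_{h_k}\setminus\Gamma_k)\le C\varepsilon\big(1+\mathcal H(\Gamma')\big). \tag{4.1}$$

We may assume that the measures $\mathcal H\llcorner\Gamma_k+\sum_i|e(z_k^i)|^2dx$, with the sum over the chosen indices, converge weakly to a finite measure $\mu$. At $\mathcal H$-a.e. $x\in\Gamma'$ the following properties hold.

- The upper density $\limsup_{r\to0}r^{1-n}\mu(\overline B_r(x))$ is finite.
- There is a $C^1$ hypersurface $M\ni x$ with $\mathcal H((\Gamma'\triangle M)\cap B_r(x))=o(r^{n-1})$.
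- For one of the limits $z=z^i$, the traces $z^\pm$ on $M$ are approximately continuous at $x$, and $z^+(x)\ne z^-(x)$.
- One piece $P_j$ of the associated partition fills the minus side of $M$. More precisely, the minus trace of $\chi_{P_j}$ equals $1$ on a subset of $M$ of density one at $x$.

If $x\in\partial\Omega$, we take the minus side to be the exterior of $\Omega$. Then $j=0$ and $z^-(x)=0$.

Put $w_k=z_k-a_k^j-z^-(x)$. Then $|w_k|\to d$ a.e., where $d=|z-z^-(x)|$ on $P_j$ and $d=\infty$ elsewhere. Let $S=|z^+(x)-z^-(x)|/2$. Choose first $s\in(0,S)$ small, and then $r$ small. By the density bound on $\mu$, Corollary 2.4 applied to $w_k$ in $B=B_r(x)$ gives sets $E_k,W_k$ with
$$\mathcal H(B\cap\partial^*E_k\setminus\Gamma_k)+\operatorname{Per}W_k\le\varepsilon r^{n-1}\quad\text{for large }k .$$
We also have $E_k\subset\Omega$. Indeed, either $B\subset\Omega$, or $x\in\partial\Omega$ and $w_k=0$ outside $\Omega$.

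Any subsequential limits $E,W$ satisfy $\{d>S\}\setminus W\subset E\subset\{d\ge s\}$. Outside a subset of $M\cap B$ of measure $o(r^{n-1})$, the set $\{d>S\}$ has full density on the plus side and $\{d<s\}$ has full density on the minus side. Such a point belongs to $\partial^*E$ if it belongs to $W^{(0)}$. For small $r$, the set $M\cap B$ lies in a $1$-Lipschitz graph, so the trace inequality gives $\mathcal H(M\cap B\setminus W^{(0)})\le C\operatorname{Per}W$. Therefore, for small $r$,
$$\mathcal H(\Gamma'\cap B\setminus\partial^*E)\le C\varepsilon r^{n-1}.$$

By the Vitali covering theorem, finitely many disjoint such balls $B^l$ cover $\Gamma'$ up to measure $\varepsilon$, and their radii satisfy $\sum_l r_l^{n-1}\le C\mathcal H(\Gamma')$. Pass to a subsequence along which all the sets $E_k^l,W_k^l$ converge. The functions
$$h_k=\sum_l\operatorname{dist}(\cdot,\partial B^l)\chi_{E_k^l},\qquad h=\sum_l\operatorname{dist}(\cdot,\partial B^l)\chi_{E^l}$$
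satisfy (4.1) and the hypotheses of (Q4).

*Step 2: proof of (a).* Start from a subsequence that realizes the lower limit. As in Corollary 2.4,
$$\mathcal H(J_h\setminus\Gamma_*)\le\liminf_k\mathcal H(J_{h_k}\setminus\Gamma_*).$$
Combine this with (4.1) and let $\varepsilon\to0$. We get $\mathcal H(\Gamma_*\cup\Gamma')\le\liminf_k\mathcal H(\Gamma_k)$. Now let $\Gamma'$ increase.

*Step 3: proof of (b).* Apply Theorem C to $\phi$ in $\Omega'$, and let $(P_j')$ be the resulting partition. The map $\phi\chi_{P_1'\cup\dots\cup P_m'}$ has its full gradient in $L^2$. As $m\to\infty$, its strain tends to $e(\phi)$, and its new jump set has measure at most $\sum_{j>m}\operatorname{Per}P_j'\to0$. After truncating its components, we may therefore assume that $\phi\in SBV^2(\Omega';\mathbb R^n)$.

By (a) and Step 1, we can choose $h_k,h$ so that $\mathcal H(\Gamma\setminus(\Gamma_*\cup J_h))$ and $\limsup_k\mathcal H(J_{h_k}\setminus\Gamma_k)$ are as small as we wish. Apply (Q4) to each component of $\phi$. Up to sets whose measure tends to zero,
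$$J_{\phi_k}\setminus\Gamma_k\subset(J_{h_k}\setminus\Gamma_k)\cup\big(J_\phi\setminus(J_h\cup\Gamma_*)\big).$$
This proves (b). ∎

### 4.2. Time discretization

Fix $t$ and a set $\Gamma_*$ of finite measure. The functional $\mathcal W(t,z)+\mathcal H(\Gamma_*\cup J_z)$ has a minimizer in $\mathcal Z$, by (Q3) and Proposition 4.1(a). For any minimizer $z$, the pair $(z,\Gamma_*\cup J_z)$ is stable at time $t$.

Start from $(z_0,\Gamma_0)$ and solve this problem successively at the times $iT/k$, adding the new jump set to the crack each time. Let $t_k$ denote the last grid time not exceeding $t$. Let $(z_k(t),\Gamma_k(t))$ be the pair obtained at time $t_k$, and put $\lambda_k(t)=\mathcal H(\Gamma_k(t))$.

Testing stability with $\phi=0$ bounds $\|e(z_k(t))\|_2$ uniformly. Comparing each minimizer with the preceding one gives
$$\mathcal W(t_k,z_k(t))+\lambda_k(t)\le\mathcal E(0)+\int_0^{t_k}\partial_t\mathcal W(s,z_k(s))\,ds, \tag{4.2}$$
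where $\partial_t\mathcal W(s,z)=2\int_\Omega\mathbb Ce(g(s)+z):e(\dot g(s))$. So the nondecreasing functions $\lambda_k$ are bounded. By Helly's theorem we may assume that $\lambda_k\to\lambda$ pointwise.

Let $s\le t$. The map $z_k(t)$ minimizes $\mathcal W(t_k,\cdot)$ on the linear space $\{z\in\mathcal Z:J_z\subset\Gamma_k(t)\}$, which contains $z_k(s)$. Hence
$$\int Q\big(e(z_k(s)-z_k(t))\big)=\mathcal W(t_k,z_k(s))-\mathcal W(t_k,z_k(t)).$$
Stability at time $s_k$ gives $\mathcal W(s_k,z_k(s))-\mathcal W(s_k,z_k(t))\le\lambda_k(t)-\lambda_k(s)$. Consequently
$$\limsup_k\|e(z_k(s))-e(z_k(t))\|_2^2\le C\big(\lambda(t)-\lambda(s)+\|g(t)-g(s)\|_{H^1}\big). \tag{4.3}$$

**The limit.** Let $D\subset[0,T]$ be a countable dense set containing $0$ and the discontinuity points of $\lambda$. By a diagonal argument, $z_k(s)\rightsquigarrow z(s)$ for all $s\in D$, with $z(0)=z_0$. Define the increasing family
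$$\Gamma(t)=\Gamma_0\cup\bigcup_{s\in D,\ s\le t}J_{z(s)} .$$
Proposition 4.1(a) gives $\mathcal H(\Gamma(t))\le\lambda(t)$.

For $t\notin D$, choose $s_m\in D$ with $s_m\uparrow t$ such that $z(s_m)$ converges in the sense of $\rightsquigarrow$, and call the limit $z(t)$. Proposition 4.1(a), with all the cracks equal to $\Gamma(t)$, gives $J_{z(t)}\subset\Gamma(t)$.

By (4.3), every weak limit point of $e(z_k(t))$ is the strong limit of $e(z(s_m))$. Thus $e(z_k(t))\rightharpoonup e(z(t))$ for every $t\in[0,T]$. Moreover (4.3) passes to the limit, so $t\mapsto e(z(t))$ is continuous in $L^2$ at every $t\notin D$.

**Stability.** Fix $t$ and $\phi\in\mathcal Z$. Apply Proposition 4.1(b) to the cracks $\Gamma_k(t)$ and the sequences $z_k(s)$, $s\in D\cap[0,t]$, with $\Gamma_*=\Gamma_0$. Pass to the limit in
$$\mathcal W(t_k,z_k(t))\le\mathcal W(t_k,\phi_k)+\mathcal H(J_{\phi_k}\setminus\Gamma_k(t)),$$
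and then let $\varepsilon\to0$. This proves stability at time $t$.

**Energy balance.** Lower semicontinuity and dominated convergence in (4.2) give
$$\mathcal E(t)\le\mathcal E(0)+\int_0^t\partial_t\mathcal W(s,z(s))\,ds .$$
For $s<s'$, testing stability at time $s$ with $z(s')$ gives
$$\mathcal E(s')-\mathcal E(s)\ge\int_s^{s'}\partial_t\mathcal W(\tau,z(s'))\,d\tau .$$
Sum over partitions of $[0,t]$ whose mesh tends to zero. Since $e(z(\cdot))$ is bounded, and continuous outside a countable set, dominated convergence gives the opposite inequality. ∎

## 5. Proof of Theorem A

Normalize $\beta=1$, and write $\mathcal G(v,A)=\int_AQ(e(v))+\mathcal H(J_v\cap A)$. Constants may now depend on $n,\mathbb C,\kappa$ and $\|g\|_\infty$.

Call $(x,r,\nu)$ *flat* if $x\in K$, $|\nu|=1$, $B=B_r(x)\Subset\Omega$, and $K\cap B$ lies in the slab $\{y:|(y-x)\cdot\nu|\le r/100\}$. For a flat triple, define the excess
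$$Y=r^{1-n}\inf_E\Big\{\int_B|e(u)|^2+\int_{B\cap\partial^*E}|\nu_E-\nu|^2\,d\mathcal H+\mathcal H\big(B\cap(K\triangle\partial^*E)\big)\Big\}.$$
The infimum is over sets $E\subset B$ of finite perimeter that agree with $\{(y-x)\cdot\nu<0\}$ outside the slab, and $\nu_E$ is the outer normal.

Let $a^\pm$ be the $L^2$ projection of $u$ onto the rigid motions in $B_{r/8}(x\pm r\nu/4)$. Put
$$J=r^{-1/2}\inf_B|a^+-a^-|,\qquad M=1+\sup_B(|a^+|+|a^-|).$$
The quantity $J$ is a version of the normalized jump of [FLS1].

### 5.1. Excess decay

**Proposition 5.1.** *Let $\alpha\in(0,1)$. There are $\tau\in(0,\frac1{16})$, $\varepsilon\in(0,1)$ and $C_1$ with the following property. Suppose that $(x,r,\nu)$ is flat and that, for some $\omega\in(0,\varepsilon]$,*
$$Y\le\omega,\qquad J\ge1/\varepsilon,\qquad rM^2\le\varepsilon\omega .$$
*Then there is a unit vector $\nu'$ such that:*

1. *$|(y-x)\cdot\nu'|\le\tau^2r/100$ for all $y\in K\cap B_{\tau r}(x)$;*
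2. *$Y(x,\tau r,\nu')\le\tau^\alpha\omega$;*
3. *$|\nu'-\nu|\le C_1\sqrt\omega$, and the motions $\tilde a^\pm$ of $(x,\tau r,\nu')$ satisfy $|\tilde a^\pm-a^\pm|\le C_1\sqrt{r\omega}$ on $B_r(x)$.*

*Proof.* Consider a sequence of minimizers and triples that satisfy the hypotheses with $\varepsilon\to0$. It suffices to prove the conclusions along a subsequence, with $\tau$ and $C_1$ independent of the sequence. We omit the index and pass to subsequences freely.

Replace $u$ by $r^{-1/2}u(x+r\,\cdot)$ and rotate, so that the ball is $B_1$ and $\nu=e_n$. The rotated quadratic forms converge. All bulk energies below are $O(\omega)$, so we may replace these forms by their limit, still called $Q$, at a cost $o(\omega)$. Since $r\to0$, the density bound (Q1) applies.

Let $A\subset B_1$ be compact. Suppose that $v=u$ outside $A$ and $\|v\|_{L^2(A)}\le CMr^{-1/2}$. The rescaled fidelity term of $v$ on $A$ is then at most $CrM^2=o(\omega)$, so
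$$\mathcal G(u,A)\le\mathcal G(v,A)+o(\omega). \tag{5.1}$$

Write $x=(x',x_n)$ and $\pi(x)=x'$. Let $D_\rho\subset\mathbb R^{n-1}$ be the disc of radius $\rho$ centred at $0$, and let $\mathsf C_\rho=D_\rho\times(-\rho,\rho)$.

**Step 1: a Lipschitz graph.** Choose $E$ for which the expression defining $Y$ is at most $2\omega$, and let $S=\partial^*E\cap\mathsf C_{2/3}$. By the divergence theorem, $\pi$ pushes $(\nu_E\cdot e_n)\mathcal H\llcorner S$ forward to Lebesgue measure on $D_{2/3}$. Since $1-\nu_E\cdot e_n=\frac12|\nu_E-e_n|^2$,
$$\pi_\#(\mathcal H\llcorner S)=\mathcal L^{n-1}+\sigma,$$
where $\sigma\ge0$ has mass at most $\omega$.

The function $h(x')=\int_{-1/2}^{1/2}\chi_E(x',t)\,dt-\frac12$ is in $BV(D_{2/3})$, with $|Dh|\le\mathcal L^{n-1}+\sigma$. By Lipschitz truncation on $\{\mathcal M\sigma\le1\}$, it agrees outside a set of measure $C\omega$ with a $C$-Lipschitz function $f$ satisfying $|f|\le1/100$.

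By the area formula, the vertical lines that meet $S$ more than once have measure at most $\omega$. So $S$ and $\operatorname{graph}f$ coincide, except over a set of measure $C\omega$. Over that set, both have area at most $C\omega$. On their common part, the normals agree a.e. up to sign. Hence
$$\int_{D_{2/3}}|\nabla f|^2+\mathcal H\big(\mathsf C_{2/3}\cap(K\triangle\operatorname{graph}f)\big)\le C\omega. \tag{5.2}$$

**Step 2: the crack lies between two graphs.** For $y\in K\cap\overline{\mathsf C}_{3/5}$, put $d(y)=|y_n-f(y')|$. The ball $B_{cd(y)}(y)$ misses the graph, and by (Q1) it contains a part of $K$ of measure at least $cd(y)^{n-1}$. Let $O$ be the union of the open discs with centre $y'$ and radius $d(y)$. By (5.2) and the Vitali lemma, $|O|\le C\omega$. Define
$$G=\{x'\in\overline D_{3/5}\setminus O:(x',f(x'))\in K\},\qquad\delta=\operatorname{dist}(\cdot,G).$$
Then $G$ is compact, $|D_{3/5}\setminus G|\le C\omega$, and $d(y)\le\delta(y')$. In particular $\delta\to0$ uniformly on $D_{3/5}$. Since $0\in K$ and $\nabla f\to0$ in $L^2$, also $f\to0$ uniformly there.

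The domains
$$U^\pm=\{x\in\mathsf C_{1/2}:\pm(x_n-f(x'))>\delta(x')\}$$
miss $K$ and are uniformly bi-Lipschitz images of a cylinder. Korn's inequality holds on them with a uniform constant (see [DRS]). By extension, there are $w^\pm\in H_0^1(B_1;\mathbb R^n)$ with
$$u=a^\pm+w^\pm\ \text{ in }U^\pm,\qquad\|w^\pm\|_{H^1}^2\le C\omega. \tag{5.3}$$

**Step 3: closing the holes at cost $o(\omega)$.** Take the Whitney cubes of $\mathbb R^{n-1}\setminus G$ that meet $D_{1/2}$, and let $\ell_i$ be their sides. Enlarge them slightly to open cubes in $D_{3/5}\setminus G$ with bounded overlap. Over each enlarged cube, take an open box $R_i$ of height $C\ell_i$ containing the corresponding part of $\{|x_n-f|\le\delta\}$. By the definition of $G$,
$$\mathsf C_{1/2}\setminus K\subset U^+\cup U^-\cup\bigcup_iR_i .$$
By (5.2) and the bound on $|D_{3/5}\setminus G|$,
$$\sum_i\Big(\mathcal H(\partial R_i)+\mathcal H(K\cap R_i)+\int_{R_i}|e(u)|^2\Big)\le C\omega .$$

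Apply Theorem D, with $p=2$ and $s=\sqrt J$, to each crack pair $\big((u-a^-)\chi_{R_i},(K\cap R_i)\cup\partial R_i\big)$, and sum over $i$. We find $t\in(\sqrt J,J/2)$ such that
$$\mathcal H_\infty\Big(\{|u-a^-|=t\}\cap\bigcup_iR_i\setminus K\Big)\le\frac{C\omega}{\log J}=o(\omega).$$
On $U^\pm$ the map $w^\pm$ is continuous and satisfies $|w^\pm|\le CI(|\nabla w^\pm|)$. By Lemma 2.1(b), the sets $U^\pm\cap\{|w^\pm|\ge\sqrt J\}$ have content at most $C\omega/J$. Cover these three sets by an open set $W$ with $\operatorname{Per}W=o(\omega)$.

We have $|u-a^-|<t$ on $U^-\setminus W$, and $|u-a^-|\ge J-\sqrt J>t$ on $U^+\setminus W$. Choose $h_0\to0$ with $h_0>\sup_{D_{1/2}}(|f|+\delta)$, and put
$$F=\big(\{|u-a^-|<t\}\cup W\big)\cap\{x_n<h_0\}\cap\mathsf C_{1/2}.$$
Then $F$ agrees with the lower half-cylinder outside $\{|x_n|\le h_0\}$. By continuity of $u$ off $K$, the set $\mathsf C_{1/2}\cap\partial^*F\setminus K$ is contained in $\partial^*W\cup(W^{(1)}\cap\{x_n=h_0\})$. Thus
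$$\mathcal H(\mathsf C_{1/2}\cap\partial^*F\setminus K)=o(\omega). \tag{5.4}$$

**Step 4: the linearized limit.** On $\mathsf C_{1/2}$, define the nonnegative measures
$$\mu_1=\frac{Q(e(u))}\omega\,dx,\qquad\mu_2=\frac{|\nu_F-e_n|^2}{2\omega}\,\mathcal H\llcorner\partial^*F,\qquad\mu_3=\frac1\omega\,\mathcal H\llcorner(K\setminus\partial^*F),$$
and let $\mu$ be their sum. By the divergence theorem and (5.4),
$$\mathcal G(u,\mathsf C_\rho)=|D_\rho|+\omega\,\mu(\mathsf C_\rho)+o(\omega)\qquad(\tfrac14\le\rho\le\tfrac12). \tag{5.5}$$
By (5.2) and $Y\le\omega$, the mass of $\mu$ is bounded by a constant $C$. Let $\bar\mu_i$ and $\bar\mu$ be the weak limits.

Let $f_0$ be the mean of $f$ on $D_{1/2}$. We may assume that $\omega^{-1/2}w^\pm\rightharpoonup\bar w^\pm$ and $\omega^{-1/2}(f-f_0)\rightharpoonup\bar f$ in $H^1$, hence strongly in $L^2$. Write $\bar w=\bar w^\pm$ on $\{\pm x_n>0\}$, and let $dx'$ denote area measure on $\{x_n=0\}$.

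By (5.2), (5.4) and the bounds on $\mu_2$ and $\mu_3$, the boundary $\partial^*F$ coincides with the upward oriented graph of $f$, up to area $C\omega$. Therefore
$$\mathcal H\llcorner\partial^*F\rightharpoonup dx',\qquad\omega^{-1/2}(\nu_F-e_n)\,\mathcal H\llcorner\partial^*F\rightharpoonup(-\nabla\bar f,0)\,dx'. \tag{5.6}$$
By convexity,
$$\bar\mu_1\ge Q(e(\bar w))\,dx,\qquad\bar\mu_2\ge\tfrac12|\nabla\bar f|^2\,dx'. \tag{5.7}$$

**Step 5: the limit is minimal and no energy is lost.** Let $\lambda$ be a weak limit of the measures
$$\omega^{-1}\big(|\nabla w^+|^2dx+|\nabla w^-|^2dx+|\nabla f|^2dx'\big).$$
Since $\int_{D_{1/2}}\delta=o(\omega)$, we can fix $\rho\in(\frac14,\frac12)$ such that $\lambda(\partial\mathsf C_\rho)=0$ and $\int_{\partial D_\rho}\delta\,d\mathcal H^{n-2}=o(\omega)$.

Let $\tilde w^\pm$ and $\tilde f$ be $H^1$ functions that agree with $\bar w^\pm$ and $\bar f$ outside compact subsets of $\mathsf C_\rho$ and $D_\rho$. We claim that
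$$\bar\mu(\mathsf C_\rho)\le\sum_\pm\int_{\mathsf C_\rho\cap\{\pm x_n>0\}}Q(e(\tilde w^\pm))+\frac12\int_{D_\rho}|\nabla\tilde f|^2. \tag{5.8}$$

Take $\rho'<\rho$ close to $\rho$, and a cutoff $\zeta\in C_c^\infty(\mathsf C_\rho;[0,1])$ equal to $1$ on $\mathsf C_{\rho'}$. Put $\zeta_0=\zeta(\cdot,0)$. Choose smooth functions $\tilde f_\omega\to\tilde f$ in $H^1$ with $\sqrt\omega\,\|\tilde f_\omega\|_\infty\to0$. Set
$$\hat w^\pm=(1-\zeta)w^\pm+\zeta\sqrt\omega\,\tilde w^\pm,\qquad\hat f=(1-\zeta_0)f+\zeta_0\big(f_0+\sqrt\omega\,\tilde f_\omega\big).$$
Then $\hat f\to0$ uniformly. Let $v=a^\pm+\hat w^\pm$ in $\mathsf C_\rho\cap\{\pm(x_n-\hat f)>0\}$, and $v=u$ outside $\mathsf C_\rho$.

By (5.3), $v$ jumps in $\overline{\mathsf C}_\rho$ only on the graph of $\hat f$ and on $\partial\mathsf C_\rho\cap\{|x_n-f|\le\delta\}$. The latter set has area $o(\omega)$. Hence
$$\mathcal G(v,\overline{\mathsf C}_\rho)\le|D_\rho|+\frac12\int_{D_\rho}|\nabla\hat f|^2+\sum_\pm\int_{\mathsf C_\rho\cap\{\pm(x_n-\hat f)>0\}}Q(e(\hat w^\pm))+o(\omega).$$
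Combine this with (5.1) and (5.5), cancel $|D_\rho|$, and divide by $\omega$. The terms containing $\nabla\zeta$ vanish in the limit, by strong $L^2$ convergence. The transition region contributes at most
$$C\lambda(\overline{\mathsf C}_\rho\setminus\mathsf C_{\rho'})+C\sum_\pm\int_{\mathsf C_\rho\setminus\mathsf C_{\rho'}}|\nabla\tilde w^\pm|^2+C\int_{D_\rho\setminus D_{\rho'}}|\nabla\tilde f|^2 .$$
This tends to zero as $\rho'\uparrow\rho$, which proves (5.8).

Take $\tilde w^\pm=\bar w^\pm$ and $\tilde f=\bar f$ in (5.8). We find that, in $\mathsf C_\rho$, equality holds in (5.7) and $\bar\mu_3=0$.

Then (5.8) says that $\bar f$ is harmonic, and that $\bar w^\pm$ solve $\operatorname{div}\mathbb Ce(\bar w^\pm)=0$ in the half-cylinders with zero traction on $\{x_n=0\}$. The standard estimates for these constant-coefficient problems give
$$\sup_{B_{1/8}}|e(\bar w)|+\sup_{D_{1/8}}\big(|\nabla\bar f|+|\nabla^2\bar f|\big)\le C .$$

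**Step 6: decay.** Let $\nu'$ be the unit vector in the direction $(-\sqrt\omega\,\nabla\bar f(0),1)$. Let $\chi\in C_c(B_{2\tau};[0,1])$ equal $1$ on $B_\tau$. Expand the square and use (5.6) and the equality in (5.7). This gives
$$\frac1\omega\int_{\partial^*F}\chi\,|\nu_F-\nu'|^2\,d\mathcal H\longrightarrow\int\chi\,|\nabla\bar f-\nabla\bar f(0)|^2dx'\le C\tau^{n+1}.$$
Also $\limsup\omega^{-1}\int_{B_\tau}|e(u)|^2\le C\tau^n$. By (5.4) and $\bar\mu_3=0$, we have $\mathcal H(B_\tau\cap(K\triangle\partial^*F))=o(\omega)$.

Inside $\mathsf C_{1/2}$, both $K$ and $\partial^*F$ lie within $o(1)$ of $\{x_n=0\}$, and $\nu'\to e_n$. So conclusion 1 eventually holds, and $F\cap B_\tau$ is admissible in the definition of $Y(0,\tau,\nu')$. Therefore
$$\limsup\ \omega^{-1}Y(0,\tau,\nu')\le C\tau,$$
with $C$ independent of $\tau$ and of the sequence. Fix $\tau$ with $C\tau<\tau^\alpha$. This gives conclusion 2.

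Finally, the balls that define $\tilde a^\pm$ eventually lie in $U^\pm$. So conclusion 3 follows from (5.3) and the bound on $\nabla\bar f(0)$, with $C_1$ depending on $\tau$. ∎

### 5.2. Iteration

At $\mathcal H$-a.e. $x_0\in K$ the following properties hold.

- We have $x_0\in J_u$, with normal $\nu_0$ and traces $u^+(x_0)\ne u^-(x_0)$.
- In $B_r(x_0)$, the set $K$ agrees up to area $o(r^{n-1})$ with a $C^1$ hypersurface through $x_0$ whose normal at $x_0$ is $\nu_0$.
- We have $\int_{B_r(x_0)}|e(u)|^2=o(r^{n-1})$.

Fix such a point, and let $\alpha=2\gamma$. By (Q1), $K\cap B_{2r}(x_0)$ lies within $o(r)$ of the tangent plane. Hence, as $r\to0$ and uniformly in $x\in K\cap B_r(x_0)$, the triple $(x,r,\nu_0)$ is flat and $Y(x,r,\nu_0)\to0$.

By the Korn–Poincaré inequality, the mean of $|u-a^\pm|$ on the ball defining $a^\pm$ is $o(\sqrt r)$. The definition of the traces and (P) then give $\sup_{B_r(x)}|a^\pm-u^\pm(x_0)|\to0$.

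Fix a small $\omega_0\le\varepsilon$, and then a small $r$. Put $r_m=\tau^mr$ and $\omega_m=\tau^{\alpha m}\omega_0$. We claim that Proposition 5.1 can be applied successively at all the scales $r_m$, for every $x\in K\cap B_r(x_0)$.

Indeed, by conclusion 3 the total change in $a^\pm$ is at most $\sum_mC_1\sqrt{r_m\omega_m}\le C\sqrt r$. So these motions stay close to $u^\pm(x_0)$. With constants depending on $x_0$, at step $m$ we then have
$$J\ge c\,r_m^{-1/2}\ge1/\varepsilon,\qquad r_mM^2\le C\tau^mr\le\varepsilon\omega_m,$$
provided $r$ is small. We obtain unit vectors $\nu_m(x)$ such that
$$Y(x,r_m,\nu_m(x))\le\omega_m,\qquad|\nu_m(x)-\nu_0|\le C\sqrt{\omega_0}\le1/100. \tag{5.9}$$

*$K$ lies in a Lipschitz graph.* Let $y\in K$ satisfy $r_{m+1}\le|y-x|<r_m$, with $m\ge1$. Conclusion 1 gives $|(y-x)\cdot\nu_m(x)|\le|y-x|/100$. Hence $|(y-x)\cdot\nu_0|\le|y-x|/50$. So in a small cylinder around $x_0$, the set $K$ is a Lipschitz graph over a relatively closed subset $A$ of a disc in $\nu_0^\perp$.

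*The graph has no holes.* Suppose that $A$ misses a point close to the centre of the disc. Then some open disc $D'$ disjoint from $A$ has on its boundary the projection of a point $x\in K$. Let $E$ be admissible for $Y(x,r_m,\nu_m(x))$. Almost every line parallel to $\nu_0$ that passes within $r_m/2$ of $x$ meets $\partial^*E\cap B_{r_m}(x)$. For large $m$, a fixed proportion of these lines pass over $D'$, and so miss $K\cap B_{r_m}(x)$. This gives $Y(x,r_m,\nu_m(x))\ge c>0$, which contradicts (5.9).

*The normal is Hölder continuous.* The normals of $K$ and $\partial^*E$ agree up to sign a.e. on their intersection. So (5.9) gives
$$\int_{K\cap B_{r_m}(x)}\big(1-(\nu_K\cdot\nu_m(x))^2\big)\,d\mathcal H\le\omega_m r_m^{n-1}=\omega_0r^{-\alpha}\,r_m^{\,n-1+\alpha}.$$
By Campanato's criterion, the graph is of class $C^{1,\alpha/2}=C^{1,\gamma}$ near $x_0$.

The set of points near which $K$ is a $C^{1,\gamma}$ hypersurface is relatively open in $K$. We have shown that it has full measure, which proves Theorem A. ∎
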